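\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\E}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{{\bf 1}}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\def\BP{{\rm BP}}
\def\PY{{\rm PY}}
\def\tr{{\rm tr}\,}

\begin{document}

\title{Minimal Newtonian energy of at most $2d$ particles on the sphere in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract.
Let $n$ equal charges on the unit sphere in $\R^d$ repel one another
with the Newtonian potential $r^{2-d}$. Thomson's problem asks for the
configuration of least energy. The answer is a regular simplex if
$n\le d+1$ and a regular cross-polytope if $n=2d$. The first case in
between is the problem of five electrons on the 2-sphere.
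We solve the problem for all $d+1<n<2d$ in all sufficiently high
dimensions. The minimizer is either an iterated bipyramid over a
simplex or an iterated pyramid over a cross-polytope. The transition
from the former to the latter occurs at
$n-d=(1.1734\ldots+o(1))\sqrt d$.
The same alternative holds for the potentials $r^{-s}$ with $s\le d$
comparable to $d$. The proof does not use a computer.
\bigskip

\section{Introduction}

For a configuration $X=\{x_1,\dots,x_n\}$ on the unit sphere
$S^{d-1}\subset\R^d$ and $s>0$, put
\[
\E_s(X)=\sum_{i<j}|x_i-x_j|^{-s}.
\]
The exponent $s=d-2$ gives the Newtonian, or harmonic, potential.
Minimizing $\E_{d-2}$ is Thomson's problem in dimension $d$.

The regular simplex ($n\le d+1$) and the regular cross-polytope ($n=2d$)
minimize $\E_s$ for every $s$; in fact they are universally optimal
\cite{CK}. For $d+1<n<2d$ there is no universally optimal configuration
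(\cite{CK}, Proposition 1.4), and much less is known.

The first such case is $d=3$, $n=5$. Here two configurations compete,
the triangular bipyramid and the square pyramid.
The bipyramid is the minimizer for the logarithmic potential by Dragnev,
Legg, and Townsend \cite{DLT}. Tumanov \cite{Tum} proves this for
biquadratic potentials, with the aim of avoiding large computations,
and singles out the same two configurations as the nontrivial critical
ones. Schwartz \cite{Sch1,Sch2} proves with a computer that the bipyramid
solves Thomson's problem, and that the pyramid overtakes it at
$s=15.048\ldots$ A few larger values of $n$ on the 2-sphere have recently
been settled, also by computer (see, e.g., \cite{KLT}).

In higher dimensions, Dragnev and Musin \cite{DM} solve the logarithmic
problem for $n=d+2$. The minimizer consists of two orthogonal regular
simplices whose sizes are as close as possible. The packing problem
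$s=\infty$ for $d+1<n\le 2d$ was solved by Rankin \cite{Ran}, and its many
solutions were described by Kuperberg \cite{Kup}. For the Newtonian
potential, Ballinger et al.\ \cite{BBC} computed putative minimizers for
$d\le32$ and $n\le64$. We are not aware of any case with $d\ge5$ and
$d+1<n<2d$ in which the Newtonian minimizer has been determined.

We show that in high dimensions two configurations, which generalize the
triangular bipyramid and the square pyramid, account for this whole
range. Let $n=d+k$, $2\le k\le d-1$, and let $e_1,\dots,e_d$ be the
standard basis of $\R^d$.

The {\it bipyramid} $\BP$ consists of $\pm e_1,\dots,\pm e_{k-1}$ and the
$d-k+2$ vertices of a regular simplex inscribed in the unit sphere of
${\rm span}(e_k,\dots,e_d)$.

For $\alpha,\beta\in[0,1]$, the {\it pyramid} $\PY(\alpha,\beta)$
consists of the points
\[
\alpha e_{k+1}\pm\sqrt{1-\alpha^2}\,e_i\quad(1\le i\le k),\qquad
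-\beta e_{k+1}+\sqrt{1-\beta^2}\,u_j\quad(1\le j\le d-k).
\]
Here the $u_j$ are the vertices of a regular simplex inscribed in the
unit sphere of ${\rm span}(e_{k+2},\dots,e_d)$. If $d-k=1$, we require
$\beta=1$. Exactly one choice of $(\alpha,\beta)$ minimizes the energy
(see Section 3). We denote the corresponding pyramid by $\PY$.
Finally, put
\[
\gamma(\kappa)=
\left(\frac{2-(2+\kappa)e^{-\kappa}}{2-2(1-\kappa)e^{\kappa}}\right)^{1/2}.
\]

\begin{thm}
\label{MainThm}
For every $\kappa_0>0$ and $\varepsilon>0$ there is $d_0$ with the
following property. Let $d\ge d_0$, $2\le k\le d-1$, and $s=2\kappa d$
with $\kappa_0\le\kappa\le1/2$. Then every minimizer of $\E_s$ among
configurations of $d+k$ points on $S^{d-1}$ is congruent to $\BP$ or to
$\PY$. It is $\BP$ if $k\le(\gamma(\kappa)-\varepsilon)\sqrt d$, and it is
$\PY$ if $k\ge(\gamma(\kappa)+\varepsilon)\sqrt d$.
\end{thm}

The Newtonian potential has $\kappa=1/2-1/d$, and
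$\gamma(1/2)=1.1734\ldots$ Thus, together with the known cases of the
simplex and the cross-polytope, the theorem solves Thomson's problem for
every $n\le2d$ in every sufficiently high dimension. For $k$ within
$\varepsilon\sqrt d$ of the transition, it remains only to compare the
energies of the two configurations. For $n=d+2$ the minimizer consists of
two orthogonal simplices whose sizes are as far apart as possible, in
contrast with the logarithmic case. We have not computed $d_0$, and our
argument does not settle small dimensions.

We use two ideas from earlier work. Bounding the potential by its tangent
lines is the simplest form of the linear programming method \cite{CK}.
Pairing a Gram matrix with a positive matrix whose range lies in its
kernel is the device of Bukh and Cox \cite{BC}. A related spectral
treatment of vectors with almost nonpositive inner products appears in
Balla \cite{Bal}. Our main tool is a lower bound in which each point
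receives a weight determined by the projection onto the kernel.

The paper is organized as follows. Section 2 collects estimates for the
potential and three lemmas of linear algebra. In Section 3 we find a
pyramid that is almost in equilibrium and derive the weighted lower bound.
In Section 4 we deduce that a minimizer contains $k+O(\log^2d)$ almost
antipodal pairs. In Section 5 we apply the bound again, more precisely,
and show that a minimizer falls into one of two Main Special Cases, with
exactly $k-1$ or exactly $k$ such pairs. In Section 6 we prove that in
these cases it is exactly $\BP$ or $\PY$.

\section{Preliminaries}

If Theorem \ref{MainThm} fails, then it fails along a sequence with
$d\to\infty$. We therefore let $k$, $s$, and a minimizer $X$ depend on
$d\to\infty$, and we pass to subsequences when convenient. The constants
$C$, $c_0>0$, and those implied by $O$, $\lesssim$, $\gtrsim$, $\asymp$,
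do not depend on $d$ or on the indices of the points. We write $x_\pm$ for
the positive and negative parts of $x$, $\|A\|$ for the Hilbert--Schmidt
norm of a matrix, and $\one_T$ for the indicator vector of a set $T$. Put
\[
\sigma=s/2=\kappa d,\qquad m=2k,\qquad M=d-k,\qquad L=\log^2d .
\]
Then $n=m+M$ and $n\asymp\sigma\asymp d$. Let $G=(t_{ij})$,
$t_{ij}=x_i\cdot x_j$, be the Gram matrix. Its kernel has dimension at
least $k$. Instead of $\E_s$ we use
\[
E=2^{\sigma+1}\E_s=\sum_{i\ne j}h(t_{ij}),\qquad h(t)=(1-t)^{-\sigma}.
\]

For $\omega>0$, the tangent line to $h$ of slope $\sigma\omega$ is
$\zeta(\omega)+\sigma\omega t$, and it touches the graph at
$t=\tau(\omega)$, where
\[
\zeta(\omega)=(\sigma+1)\omega^{\sigma/(\sigma+1)}-\sigma\omega,\qquad
\tau(\omega)=1-\omega^{-1/(\sigma+1)}.
\]
The function $\zeta$ is concave, $\zeta(0)=0$, $\zeta\le\zeta(1)=1$, and
$\zeta'=-\sigma\tau$. On compact subsets of $(0,\infty)$, up to errors
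$O(1/d)$, we have
\begin{equation}
\label{approx}
\zeta(\omega)=\omega-\omega\log\omega,\qquad
\sigma\tau(\omega)=\log\omega,\qquad \sigma\tau'(\omega)=1/\omega.
\end{equation}
For $\omega\ge0$ put $B(\omega,t)=h(t)-\zeta(\omega)-\sigma\omega t\ge0$.
Since $h(t)>0$ and $h(t)\ge1+\sigma t$,
\begin{equation}
\label{Blin}
B(\omega,t)\ge-\sigma\omega t-1,\qquad
B(\omega,t)\ge1-\zeta(\omega)-\sigma(\omega-1)t.
\end{equation}

We measure deviations of inner products by the even convex function
\[
\Phi(x)=\frac{x^2}{|x|+1/\sigma}\asymp\min(\sigma x^2,|x|).
\]
It satisfies $\Phi(x+y)\le2\Phi(x)+2\Phi(y)$. By Jensen's inequality, if
$\rho$ is the sum of at most $l$ numbers $\xi_i$, then
\begin{equation}
\label{Jensen}
\rho^2\le(|\rho|+l/\sigma)\sum\Phi(\xi_i).
\end{equation}
For $\omega$ in a compact subset of $(0,\infty)$ and all $t<1$, we have
\begin{equation}
\label{BPhi}
B(\omega,t)\gtrsim\sigma\,\Phi(t-\tau(\omega)).
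\end{equation}
Indeed, $h''\gtrsim\sigma^2$ on $[\tau(\omega)-1/\sigma,1)$, which proves
\eqref{BPhi} on this interval. To the left of it, \eqref{BPhi} follows by
convexity.

We call a symmetric matrix $Q$ a {\it contraction} if its eigenvalues lie
in $[0,1]$. Since $Q$ and $Q-Q^2$ are then positive semidefinite,
\begin{equation}
\label{contr}
Q_{ij}^2\le Q_{ii}Q_{jj},\qquad
\sum_{j\ne i}Q_{ij}^2\le Q_{ii}(1-Q_{ii})\le1/4.
\end{equation}
For the contraction under discussion we always write
\[
y_i=2Q_{ii},\qquad \bar y_i=\min(y_i,1).
\]
The model to keep in mind is the projection onto the relations
$x_i+x_j=0$ given by antipodal pairs. For it, $y_i=1$ on the paired points
and $y_i=0$ on the others.

\begin{lemma}
\label{row}
Let $H$ be the Gram matrix of $N$ vectors $x_j$ of length at most 1, with
$H_{ij}\le\eta$ for $i\ne j$, where $\eta>0$. Let $P$ be an orthogonal
projection commuting with $H$. Let $A_i$ be the sum of $|H_{ij}|$ over all
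$j$ with $H_{ij}<-\eta$. If $H_{ii}=1$, then
\[
(2P_{ii}-1)_+\le2(HP)_{ii}+N\eta^2+\eta A_i^2 .
\]
\end{lemma}

\proof
Put $W=\sum H_{ij}^2$ and $x=\sum|H_{ij}|x_j$, both sums being over $j$
with $H_{ij}<-\eta$. Then $W=-x_i\cdot x$, so
$W^2\le|x|^2\le W+\eta A_i^2$, and $W\le1+\eta A_i^2$. Hence
$\sum_{j\ne i}H_{ij}^2\le1+N\eta^2+\eta A_i^2$. By the Cauchy--Schwarz
inequality and \eqref{contr},
\[
P_{ii}=(HP)_{ii}-\sum_{j\ne i}H_{ij}P_{ij}
\le(HP)_{ii}+\tfrac12(1+N\eta^2+\eta A_i^2)^{1/2}.
\]
Since $(HP)_{ii}\ge0$, the lemma follows.
$\square$

\begin{lemma}
\label{pairs}
Let $Q$ be a contraction and let $t_{ij}=t_{ji}\in[-1,1]$. The pairs
$\{i,j\}$, $i\ne j$, with $Q_{ij}>2/5$ are disjoint. Let $q$ be their
number and $T$ their union. Suppose that
\[
\sum_i\bar y_i(1-\bar y_i)\le\ell,\qquad
\sum_{\rm pairs}2Q_{ij}(-t_{ij})\ge\tr Q-\ell.
\]
Then
\[
|q-\tr Q|+\sum_{\rm pairs}(1+t_{ij})+\sum_i|y_i-\one_T(i)|\lesssim\ell.
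\]
\end{lemma}

\proof
By \eqref{contr}, the pairs are disjoint and $y_i>2/5$ on $T$. Hence
$\sum_T(1-\bar y_i)\le5\ell/2$, and $2q\le2\,\tr Q+5\ell/2$.
Since $2Q_{ij}\le1$, we also have
$\tr Q-\ell\le\sum_{\rm pairs}(t_{ij})_-\le q$.
This bounds the first two terms, because $1+t\le2(1-t_-)$.
The numbers $y_i-\one_T(i)$ have sum $2\,\tr Q-2q=O(\ell)$, and the sum of
their negative parts is at most $5\ell/2$. This bounds the third term.
$\square$

\begin{lemma}
\label{frame}
Suppose $f\cdot Gf\gtrsim|f|^2$ on a subspace $\U\subset\R^n$. Put
$U=\{\sum f_jx_j: f\in\U\}$. Then $\dim U=\dim\U$. For $x\in\R^d$, the
length of the projection of $x$ to $U$ is at most $C$ times the length of
the projection of the vector $(x\cdot x_j)_{j=1}^n$ to $\U$.
\end{lemma}

\proof
The map $f\mapsto\sum f_jx_j$ is injective on $\U$. A unit vector of $U$
is the image of some $f$ with $|f|\le C$, and its inner product with $x$
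is $\sum f_j(x\cdot x_j)$.
$\square$

\section{Equilibrium equations and a lower bound}

The pyramid $\PY(\alpha,\beta)$ has two layers, of $m$ and $M$ points.
The inner products in the first layer are $a=\alpha^2$ and $2a-1$. Those
between the layers are $b=-\alpha\beta$. Those in the second layer are
$c$, where $M\beta^2=1+(M-1)c$. The energy is
\begin{equation}
\label{EPY}
m(m-2)h(a)+mh(2a-1)+2mMh(b)+M(M-1)h(c).
\end{equation}
This is a strictly convex function of $(a,b,c)$ on the convex set
$0\le a<1$, $0\le\beta^2\le1$, $b^2\le a\beta^2$, wherever it is finite
(the variable $c$ is absent if $M=1$). It increases with $b$. Hence it has
a unique minimum point, and $b=-\alpha\beta$ there. This justifies the
definition of $\PY$.

We use a simpler pyramid for reference. We look for $\lambda,\mu>0$ such
that the numbers
\[
a=\tau(\lambda),\qquad b=\tau(\sqrt{\lambda\mu}),\qquad c=\tau(\mu)
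\]
satisfy
\begin{equation}
\label{equil}
m\sqrt\lambda\,a+M\sqrt\mu\,b=0,\qquad
m\sqrt\lambda\,b+\sqrt\mu\,(1+(M-1)c)=0.
\end{equation}
These are the equilibrium equations for \eqref{EPY} with the first two
terms replaced by $m^2h(a)$. The equation
\[
(1-1/\nu)(m\nu^\sigma+M)=1
\]
has a unique root $\nu>1$. Put
\[
r=\nu^{-\sigma-1},\qquad a=\frac{Mr(\nu-1)}{m+Mr\nu},\qquad
\lambda=(1-a)^{-\sigma-1},\qquad \mu=r^2\lambda.
\]
Then $1-b=(1-a)\nu$ and $1-c=(1-a)\nu^2$, so \eqref{equil} reads
\[
m+Mr=(1-a)(m+Mr\nu)=(1-a)(m\nu+(M-1)r\nu^2).
\]
This holds by the choice of $a$ and $\nu$. From now on $a,b,c,\lambda,\mu$
have these values.

Since $m+M\ge d$, we have $1-1/\nu\le1/d$. Hence
$\nu^\sigma\le e^{1/2}+o(1)$ and $\nu-1\asymp1/d$. Also $0<a\le\nu-1$.
Using \eqref{equil} we obtain
\begin{gather}
1<\lambda\le e^{1/2}+o(1),\qquad r\ge e^{-1/2}-o(1),\qquad
\lambda-\mu\gtrsim1,
\label{size1}\\
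a\asymp M/d^2,\quad -b\asymp k/d^2,\quad c=O(1/d),\quad
1+(M-1)c\asymp k^2/d^2.
\label{size2}
\end{gather}
In particular, $\lambda<2-c_0$ and $r>1/2$. If $k=o(d)$, then
$\sigma\log\nu=\kappa+O(k/d)$, so
\begin{equation}
\label{size3}
\lambda=e^\kappa+O(k/d),\qquad\mu=e^{-\kappa}+O(k/d).
\end{equation}

By \eqref{equil}, the numbers $a,b,c$ are those of a pyramid. In this
pyramid, the sum of the points with weights $\sqrt\lambda$ in the first
layer and $\sqrt\mu$ in the second is zero. Let $E^*$ be its energy. A
minimizer has $E\le E^*\lesssim d^2$. Since $h(t)\ge e^{\sigma t}$, a
minimizer satisfies
\begin{equation}
\label{eta}
t_{ij}\le\eta:=C(\log d)/d,\qquad i\ne j.
\end{equation}

We now derive the lower bound. Introduce the quadratic polynomial
\[
Y(x)=x^2\zeta(\lambda)+2x(n-x)\zeta(\sqrt{\lambda\mu})+(n-x)^2\zeta(\mu).
\]

\begin{prop}
\label{identity}
Let $Q$ be an $n\times n$ contraction. Put
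\[
w_i=\sqrt{\mu+(\lambda-\mu)y_i},\qquad
\omega_{ij}=w_iw_j-2\lambda Q_{ij}.
\]
Then $\omega_{ij}\ge\mu(1-2Q_{ij})\ge0$ for $i\ne j$. For every
configuration, with $B_{ij}=B(\omega_{ij},t_{ij})$,
\begin{equation}
\label{id}
E=\sum_{i\ne j}\bigl(\zeta(\omega_{ij})+B_{ij}\bigr)
+\sigma\Bigl|\sum w_ix_i\Bigr|^2
-2\sigma\lambda\,\tr(QG)-\sigma\mu(n-2\,\tr Q).
\end{equation}
Moreover,
\begin{equation}
\label{concave}
\sum_{i,j}\zeta(w_iw_j)\ge Y(2\,\tr Q)
+c_0d\sum\bar y_i(1-\bar y_i)-Cd\sum(y_i-1)_+.
\end{equation}
\end{prop}

\proof
By the Cauchy--Schwarz inequality and \eqref{contr},
\[
w_iw_j\ge\mu+(\lambda-\mu)\sqrt{y_iy_j}\ge\mu+2(\lambda-\mu)Q_{ij},
\]
which gives the first assertion. To get \eqref{id}, sum the equalities
$h(t_{ij})=\zeta(\omega_{ij})+B_{ij}+\sigma\omega_{ij}t_{ij}$ and note that
$\omega_{ii}=\mu(1-y_i)$.

By \eqref{approx}, the second derivative of $x\mapsto\zeta(\sqrt x)$ at
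$x=\omega^2$ is $(\log\omega-1+o(1))/(4\omega^3)$. By \eqref{size1}, it is
at most $-c_0$ for $\mu\le\omega\le\lambda$. Hence $\zeta(w_iw_j)$ is
uniformly strictly concave in each of the variables $y_i,y_j\in[0,1]$.
So it exceeds its bilinear interpolation from the corners of the square by
at least a constant times $y_i(1-y_i)$. Summing over $i,j$ gives
\eqref{concave} when all $y_i\le1$. In general, we replace $y_i$ by
$\bar y_i$. This changes $\sum\zeta(w_iw_j)$ and $Y(\sum y_i)$ by
$O(d\sum(y_i-1)_+)$.
$\square$
\medskip

The number $\chi=Y'(m)+\sigma\mu$ will play the role of the cost of
putting one point into an antipodal pair. It satisfies
\begin{equation}
\label{chi}
\sigma\mu\le\chi\le\sigma\lambda-c_0d.
\end{equation}
Indeed, $Y'(m)=2\psi(\sqrt\lambda)-2\psi(\sqrt\mu)$, where
$\psi(w)=m\zeta(w\sqrt\lambda)+M\zeta(w\sqrt\mu)$ is concave. By
\eqref{equil}, $\psi'(\sqrt\lambda)=0$ and
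$\psi'(\sqrt\mu)=\sigma\sqrt\mu(1-c)$. Hence
$0\le Y'(m)\le2\sigma\sqrt\mu(\sqrt\lambda-\sqrt\mu)+O(1)$, and so
$\chi\le\sigma\lambda-\sigma(\sqrt\lambda-\sqrt\mu)^2+O(1)$.

A {\it matching} is a family of disjoint pairs of indices. For a matching
we use the following notation. The number of pairs is $q$, their union is
$T$, and the set of unpaired indices is $S$. We put $v_p=x_i+x_j$ for a
pair $p=\{i,j\}$, so that $|v_p|^2=2(1+t_{ij})$, and
\[
z=\sum_{i\in T}x_i,\qquad z'=\sum_{i\in S}x_i.
\]
We call an entry $(i,j)$ {\it ordinary} if $i\ne j$ and $\{i,j\}$ is not a
pair. A star indicates summation over ordinary entries. The matrix $G^0$
has 1 on the diagonal and $-1$ at the pairs. Its ordinary entries are $a$,
$b$, or $c$ according as both, one, or neither of the indices belong to
$T$. We put $R=G-G^0$.

Let $\U_1$ be the space of vectors $f$ supported in $T\cup S$ such that
$f_i=-f_j$ for every pair $\{i,j\}$ in $T$. Let $\U_2$ be its subspace
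given by $\sum_Sf_j=0$. For $f\in\U_1$,
\begin{equation}
\label{form}
f\cdot G^0f=2\sum_Tf_i^2+(1-c)\sum_Sf_j^2+c\Bigl(\sum_Sf_j\Bigr)^2.
\end{equation}

Let $Q_T$ be the projection onto the vectors supported in $T$ and constant
on each pair. For $Q=Q_T$ we have $\omega_{ij}=0$ at the pairs,
$\tau(\omega_{ij})=G^0_{ij}$ at the ordinary entries, and
\[
\sum_{i\ne j}\zeta(\omega_{ij})=Y(2q)-4q\zeta(\lambda)-(n-2q)\zeta(\mu),
\qquad 2\,\tr(Q_TG)=\sum|v_p|^2.
\]
Applying \eqref{id} to the reference pyramid, in which $|v_p|^2=4a$, we get
\begin{equation}
\label{Estar}
E^*=Y(m)-2m\zeta(\lambda)-M\zeta(\mu)-\sigma\mu M-2\sigma\lambda ma+o(1).
\end{equation}
Therefore, for every configuration and every matching,
\begin{equation}
\label{matchid}
\begin{split}
E-E^*={}&2\chi(q-k)-\sigma\lambda\Bigl(\sum|v_p|^2-2ma\Bigr)\\
&+\sigma\Bigl|\sum w_ix_i\Bigr|^2+\sum_{i\ne j}B_{ij}+O(1+(q-k)^2).
\end{split}
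\end{equation}

\begin{lemma}
\label{EBP}
Let $k\le d^{3/5}$ and $\Gamma=m^2(1-\zeta(\lambda))$. Then
\[
E(\BP)-E^*=\Gamma-2\chi+o(d)
=4\bigl(1-(1-\kappa)e^\kappa\bigr)\bigl(k^2-\gamma(\kappa)^2d\bigr)+o(d).
\]
\end{lemma}

\proof
Apply \eqref{matchid} to $\BP$ and its $k-1$ antipodal pairs. We have
$v_p=0$, $\sum w_ix_i=0$, and $\sigma ma=O(k)$. The terms $B_{ij}$ with
$i,j\in T$ add up to $\Gamma+O(k)$. For the other terms,
$B_{ij}\lesssim\sigma^2R_{ij}^2$. By \eqref{size2}, $R_{ij}=O(k/d^2)$
between $T$ and $S$, and $R_{ij}=-1/(M+1)-c=O(d^{-2}+k^2d^{-3})$ within
$S$. So these terms add up to $O(1+k^3/d)=o(d)$. This proves the first
equality. By \eqref{approx} and \eqref{size3},
\[
\Gamma=4k^2(1-(1-\kappa)e^\kappa)+o(d),\qquad
\chi=d(2-(2+\kappa)e^{-\kappa})+o(d),
\]
which gives the second.
$\square$

\section{Almost antipodal pairs}

From now on $X$ is a minimizer, so $E\le E^*$ and $E\le E(\BP)$.

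\begin{prop}
\label{rough}
There is a matching such that
\[
|q-k|+\sum|v_p|^2+\ssum\Phi(R_{ij})\lesssim L.
\]
Furthermore, $G$ has $O(L)$ eigenvalues in the interval $(0,1/2)$.
\end{prop}

\proof
Let $P$ be the orthogonal projection onto a $k$-dimensional subspace of
$\ker G$. Take the matching formed by the pairs with $P_{ij}>2/5$, and
apply Proposition \ref{identity} to $Q=P$. At the ordinary entries,
$\omega_{ij}\ge\mu/5$. Put $\tau_{ij}=\tau(w_iw_j)$, so that
$\sigma\tau_{ij}=\log w_i+\log w_j+O(1/d)$. Since $P$ has operator norm 1,
we have $\sum_{i,j}P_{ij}\log w_j=O(n)$. Also $\sum P_{ij}^2=k$ and
$\sum|P_{ij}|\le n\sqrt k$. There are only $O(n)$ entries that are not
ordinary. It follows that
\begin{equation}
\label{linear}
\ssum\tau_{ij}P_{ij}=O(1).
\end{equation}
At the ordinary entries, Taylor's formula gives
$\zeta(\omega_{ij})=\zeta(w_iw_j)+2\lambda\sigma\tau_{ij}P_{ij}+O(P_{ij}^2)$.
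Hence $\sum_{i\ne j}\zeta(\omega_{ij})=\sum_{i,j}\zeta(w_iw_j)+O(d)$.
By \eqref{Estar}, $E\le Y(m)-\sigma\mu M+O(d)$. So \eqref{id} and
\eqref{concave} yield
\begin{equation}
\label{D}
D:=1+\sum\bar y_i(1-\bar y_i)+\frac1\sigma\ssum B_{ij}
\lesssim1+\sum(y_i-1)_+.
\end{equation}

Put $\Phi_i=\sum_j^*\Phi(t_{ij}-\tau_{ij})$. Since
$\tau(\omega_{ij})-\tau_{ij}=O(|P_{ij}|/\sigma)$, inequality \eqref{BPhi}
gives $\sum\Phi_i\lesssim D+k/\sigma\lesssim D$. We apply Lemma \ref{row}
to $G$ and $P$, with $\eta$ from \eqref{eta}. An ordinary entry with
$t_{ij}<-\eta$ satisfies $|t_{ij}|\lesssim\Phi(t_{ij}-\tau_{ij})$, so
$A_i\lesssim1+\Phi_i$. Since $y_i\le2$,
\[
(y_i-1)_+\lesssim L/d+\min(1,\eta\Phi_i^2)\le L/d+\sqrt\eta\,\Phi_i.
\]
Now \eqref{D} gives $D\lesssim L+\sqrt\eta\,D$, that is, $D\lesssim L$.

Next we use $\tr(PG)=0$, the estimate \eqref{linear}, and the elementary
inequality $|xP_{ij}|\le2\Phi(x)+P_{ij}^2/\sigma$ with
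$x=t_{ij}-\tau_{ij}$. We get
\[
\sum_{\rm pairs}2P_{ij}(-t_{ij})=k+\ssum t_{ij}P_{ij}=k+O(L).
\]
By Lemma \ref{pairs}, the quantities $|q-k|$, $\sum|v_p|^2$, and
$\sum|y_i-\one_T(i)|$ are $O(L)$. At the ordinary entries,
\[
\Phi(\tau_{ij}-G^0_{ij})\le\sigma(\tau_{ij}-G^0_{ij})^2
\lesssim(|y_i-\one_T(i)|+|y_j-\one_T(j)|)/\sigma.
\]
Hence $\sum^*\Phi(R_{ij})\lesssim L$.

Finally, replace the ordinary entries of $G^0$ by zeros. The resulting
matrix $G^1$ has $q$ zero eigenvalues, and its other eigenvalues are at
least 1. By what we have proved, $\|G-G^1\|^2\lesssim L$. By the
Hoffman--Wielandt inequality, $G$ has at most $q+O(L)=k+O(L)$ eigenvalues
below $1/2$. At least $k$ of them are zero.
$\square$

\section{Cases 1 and 2}

We distinguish {\it Case 1}, in which $k\ge d/2$, and {\it Case 2}, in
which $k<d/2$. We say that $X$ is in a {\it Main Special Case} if it has
a matching with $\|R\|=o(1)$ for which one of the following holds.
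\begin{itemize}
\item[(A)] $q=k-1$, $k\le d^{3/5}$, and $z=o(1)$.
\item[(B)] $q=k$, $E=E^*+o(d)$, $\sum|v_p|^2\le2ma+o(1)$, and
$\sum^*\Phi(R_{ij})=o(1)$. In Case 2, also $|z|\gtrsim1$.
\end{itemize}

\begin{prop}
\label{Case12}
After passing to a subsequence, $X$ is in one of the Main Special Cases.
\end{prop}

The proof occupies the rest of this section. Start with the matching of
Proposition \ref{rough} and put $\delta=d^{-1/10}$. Let $F$ consist of the
indices of the ordinary entries with $|R_{ij}|>\delta$, their partners in
the matching, and the indices of the pairs with $|v_p|^2>\delta$. We remove
$F$ from $T$ and $S$. Until further notice, $T$, $S$, $q$, $z$, $Q_T$,
$\U_1$, $\U_2$ refer to what remains, whereas $G^0$, $R$, and the word
``ordinary'' keep their meaning. Then
\begin{equation}
\label{clean}
|F|+|q-k|+\bigl||S|-M\bigr|\lesssim L/\delta,\qquad
\sum_{(i,j)\notin F\times F}R_{ij}^2\lesssim\delta L.
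\end{equation}

We claim that
\begin{equation}
\label{opening}
\sum_{p\subset T}|v_p|^2\le2ma+o(1).
\end{equation}
We may assume $q\ge1$. Let $\Pi$ be the projection onto the vectors in the
range of $Q_T$ whose components add up to zero. Then
\begin{equation}
\label{V}
\tr(G\Pi)=\frac12\sum_{p\subset T}|v_p|^2-\frac{|z|^2}{2q},\qquad
\frac{|z|^2}{2q}=\frac{\one_T\cdot G\one_T}{2q}=ma+o(1).
\end{equation}
We have $G^0\Pi=-2a\Pi$, so $\|G\Pi\|^2\lesssim\delta L$. Take an
orthonormal basis of eigenvectors of $G$. An eigenvector $f$ with
eigenvalue $\xi$ contributes $\xi|\Pi f|^2$ to $\tr(G\Pi)$, and
$\xi|\Pi f|=|\Pi Gf|$. So the eigenvalues $\xi\ge1/2$ contribute at most
$2\|G\Pi\|^2$ in total. Each of the $O(L)$ eigenvalues in $(0,1/2)$
contributes at most $\|G\Pi\|$. Thus $\tr(G\Pi)=o(1)$, which proves
\eqref{opening}.

We next show that the points of $F$, with one more vector in Case 2,
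satisfy $(k-q)_+$ approximate linear relations.
\medskip

{\bf Case 1.}
Put $\U=\U_1$ and $F'=F$. By \eqref{size2} and \eqref{clean},
$1+(|S|-1)c\gtrsim1$. So \eqref{form} and \eqref{clean} give
$f\cdot Gf\gtrsim|f|^2$ on $\U$. Let $U$ be the subspace in Lemma
\ref{frame}, and let $x^U$ denote the projection of $x$ to $U$. By that
lemma,
\begin{equation}
\label{proj}
\sum_{i\in F}|x_i^U|^2\lesssim\sum_{i\in F,\,j\notin F}t_{ij}^2
\lesssim\delta L+|F|/d=o(1).
\end{equation}

{\bf Case 2.}
Here the points of $S$ may be almost dependent, so we must use $\U_2$.
We make up for the lost dimension with the vector
\[
x_0=z/K,\qquad K=\max(2,|z|).
\]
We have
\begin{equation}
\label{z}
|z|^2=\sum_{p\subset T}|v_p|^2+2q(2q-2)a+\ssum_{i,j\in T}R_{ij}.
\end{equation}
By \eqref{Jensen} the last sum is $O(L+q\sqrt{L/d})$. Since $a\asymp1/d$,
it follows that
\begin{equation}
\label{qK}
q\lesssim K\sqrt{dL},\qquad k\lesssim K\sqrt{dL}.
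\end{equation}
In particular, $x_0\cdot x_j\le2q\eta/K\le\eta':=C\eta\sqrt{dL}$ for all
$j\notin T$.

Put $\rho_j=\sum^*_{i\in T}R_{ij}$. Then $z\cdot x_j-\rho_j$ equals $2qb$
for $j\in S$, and it equals $(2q-2)a+|v_p|^2/2$ for $j\in p\subset T$.
If $p=\{j,l\}\subset T$, then both $z\cdot x_j$ and $z\cdot x_l$ are at
most $2q\eta+\delta\lesssim K\sqrt\delta$. Their sum is
$z\cdot v_p\ge-K\sqrt\delta$. Hence $|\rho_j|\lesssim K\sqrt\delta$ on $T$.
By \eqref{Jensen} and \eqref{qK}, for every $j$,
\[
\rho_j^2\lesssim(|\rho_j|+K\sqrt\delta)\ssum_{i\in T}\Phi(R_{ij}).
\]
So there are $O(L/\sqrt\delta)$ indices $j\in S$ with
$|\rho_j|>K\sqrt\delta$. We move them from $S$ to $F$. This does not
change $T$ or $z$, and \eqref{clean} remains true. Now
$\sum_{j\notin F}\rho_j^2\lesssim K\sqrt\delta L$.

Put $\U=\U_2$ and $F'=F\cup\{0\}$. By \eqref{form} and \eqref{clean},
Lemma \ref{frame} applies, and \eqref{proj} holds as before. The vector
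$(z\cdot x_j-\rho_j)_j$ is orthogonal to $\U$. Hence also
$|x_0^U|^2\lesssim\sqrt\delta L=o(1)$.
\medskip

In both cases, $\dim U^\perp=|F'|-(k-q)$ and
$\sum_{i\in F'}|x_i^U|^2=o(1)$. Let $H$ be the Gram matrix of the vectors
$x_i$, $i\in F'$. Their components in $U^\perp$ satisfy at least $(k-q)_+$
independent linear relations. Therefore the $(k-q)_+$ smallest eigenvalues
of $H$ have sum $o(1)$. Let $P$ be the projection onto the span of
corresponding eigenvectors. Then $HP$ is positive semidefinite and
\begin{equation}
\label{HP}
\tr P=(k-q)_+,\qquad \tr(HP)=o(1).
\end{equation}
Put $y_0=2P_{00}\in[0,2]$. In Case 1 we put $y_0=0$ and $x_0=0$, and omit
all terms with the index 0.

Let $P_F$ be the $F\times F$ block of $P$. We apply Proposition
\ref{identity} to the contraction $Q=Q_T+P_F$, for which
$2\,\tr Q=m+2(q-k)_+-y_0$. Put
\[
B_T=\ssum_{i,j\in T}B_{ij},\qquad
D_F=\sum_{i\in F}\bar y_i(1-\bar y_i)
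+\sum_{i,j\in F,\ i\ne j}(1-2P_{ij})|t_{ij}|.
\]
Both quantities are nonnegative.

\begin{lemma}
\label{fine}
We have
\[
E\ge E^*+2\chi(q-k)_++y_0(\sigma\lambda|x_0|^2-\chi)+B_T+c_0dD_F-o(d).
\]
\end{lemma}

\proof
Recall that $|F|\lesssim d^{1/10}L$ and $\eta\le\eta'\lesssim d^{-1/2}L$.
By Lemma \ref{row} and \eqref{HP},
$\sum_F(y_i-1)_+\lesssim\tr(HP)+\eta'|F'|^3=o(1)$.
For $i\ne j$ outside $F\times F$, we have $\omega_{ij}=0$ at the pairs and
$\omega_{ij}=w_iw_j$ elsewhere. Hence
\[
\sum_{i\ne j}\zeta(\omega_{ij})
=\sum_{i,j}\zeta(w_iw_j)-2m\zeta(\lambda)-M\zeta(\mu)+o(d).
\]
We combine this with \eqref{id}, \eqref{concave}, \eqref{Estar}, and
\eqref{opening}, and expand $Y$ at $m$. The result is
\begin{equation}
\label{fine1}
\begin{split}
E\ge E^*&+\chi(2(q-k)_+-y_0)-2\sigma\lambda\,\tr(P_FG)\\
&+c_0d\sum_F\bar y_i(1-\bar y_i)+\sum_{i\ne j}B_{ij}-o(d).
\end{split}
\end{equation}
By \eqref{HP},
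\begin{equation}
\label{fine2}
-2\sigma\lambda\,\tr(P_FG)=\sigma\lambda y_0|x_0|^2
-4\sigma\lambda\sum_{j\in F}P_{0j}(-x_0\cdot x_j)-o(d).
\end{equation}

In Case 2 we cancel the last sum against the terms $B_{ij}$ with $i\in T$,
$j\in F$. Put $\theta_j=2\sqrt\lambda\,(P_{0j})_+/(Kw_j)$. Then
$0\le\theta_j\le1/(Kr)\le1$. By \eqref{Blin},
$B_{ij}\ge\theta_j(-\sigma\sqrt\lambda\,w_jt_{ij}-1)$. Using \eqref{qK},
we obtain
\[
\sum_{i\in T}(B_{ij}+B_{ji})
\ge4\sigma\lambda(P_{0j})_+(-x_0\cdot x_j)-C\sqrt{dL}.
\]
If $P_{0j}<0$, then $P_{0j}(-x_0\cdot x_j)\le\eta'$. So the cancellation
takes place with an error $O(|F|(\sqrt{dL}+\sigma\eta'))=o(d)$.

For distinct $i,j\in F$, by \eqref{Blin}, \eqref{eta}, and Proposition
\ref{identity},
\[
B_{ij}\ge\sigma\mu(1-2P_{ij})|t_{ij}|-C\log d.
\]
Since $|F|^2\log d=o(d)$, the lemma follows from \eqref{fine1} and
\eqref{fine2}.
$\square$
\medskip

The bound is affine in $y_0$. The endpoint $y_0=0$ will give the pyramid,
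and $y_0=2$ will give the bipyramid.

In Case 1, since $E\le E^*$, Lemma \ref{fine} gives $q\le k$, $D_F=o(1)$,
and $E=E^*+o(d)$.

In Case 2, put
\[
\Delta_1=E^*-E+B_T\ge0,\qquad
\Delta_2=\Delta_1+2\sigma\lambda|x_0|^2-2\chi.
\]
Then Lemma \ref{fine} takes the form
\begin{equation}
\label{two}
(1-y_0/2)\Delta_1+(y_0/2)\Delta_2+2\chi(q-k)_++c_0dD_F\le o(d).
\end{equation}
If $|z|\ge2$, then $|x_0|=1$, and $\Delta_2\gtrsim d$ by \eqref{chi}.
Let $|z|<2$. Then $k\lesssim\sqrt{dL}$ by \eqref{qK}. The second inequality
in \eqref{Blin} gives $B_T\ge\Gamma-\sigma(\lambda-1)|z|^2-o(d)$. Since
$E\le E(\BP)$ and $x_0=z/2$, Lemma \ref{EBP} gives
\[
\Delta_1\ge2\chi-\sigma(\lambda-1)|z|^2-o(d),\qquad
\Delta_2\ge\sigma(1-\lambda/2)|z|^2-o(d).
\]
Recall that $\lambda<2-c_0$. Thus every term in \eqref{two} is bounded
below by $-o(d)$, and so every term is $o(d)$. In particular, $q\le k$ and
$D_F=o(1)$. After passing to a subsequence, there are two possibilities.
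\begin{itemize}
\item[(a)] $z=o(1)$. Then $k\le d^{3/5}$ and $\Delta_1\gtrsim d$, so
$y_0\to2$.
\item[(b)] $|z|\gtrsim1$. Then $\Delta_2\gtrsim d$, so $y_0\to0$. Hence
$\Delta_1=o(d)$ and $E=E^*+o(d)$.
\end{itemize}

It remains to find the missing pairs inside $F$. In all cases
$P_{00}|x_0|^2=o(1)$. So \eqref{HP} gives
$\sum_FH_{0j}P_{0j}=(HP)_{00}-P_{00}|x_0|^2=o(1)$, and then
$\tr(P_FG)=o(1)$. Since $D_F=o(1)$, the sum of $|t_{ij}|$ over distinct
$i,j\in F$ with $P_{ij}\le2/5$ is $o(1)$. Therefore Lemma \ref{pairs}
applies to $P_F$ with $\ell=o(1)$. It produces $k-q-y_0/2+o(1)$ pairs in
$F$, for which $\sum|v_p|^2=o(1)$.

Add these pairs to those of $T$. The new matching has $k-1$ pairs in (a),
and $k$ pairs in (b) and in Case 1. The vector $z$ changes by $o(1)$,
because by \eqref{eta} the sum over the added pairs satisfies
$|\sum v_p|^2\le\sum|v_p|^2+\eta|F|^2$. Outside $F\times F$, the matrix
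$G^0$ changes in $O(n|F|)$ entries, each by $O(1/d)$. Together with
\eqref{clean} and the preceding paragraph, this shows that $\|R\|=o(1)$
for the new matching. Thus (a) leads to (A).

In (b) and in Case 1, \eqref{opening} holds for the new matching. Then
\eqref{matchid} and $E\le E^*$ give $\sum B_{ij}=o(d)$ for this matching.
By \eqref{BPhi}, $\sum^*\Phi(R_{ij})=o(1)$, so (B) holds. Proposition
\ref{Case12} is proved.
$\square$

\section{Main Special Cases}

We now remove the error terms. In each case convexity gives a gain in
energy, which we compare with a loss caused by the vectors $v_p$. The loss
is of smaller order, because a vector in $\R^d$ is controlled by its inner
products with the points of the configuration.
\medskip

{\bf Case (A).}
Here $|S|=M+2$. Put $c'=-1/(M+1)$. At the ordinary entries put
$R'_{ij}=t_{ij}-c'$ if $i,j\in S$, and $R'_{ij}=t_{ij}$ otherwise. Let
$\Sigma=\sum^*\Phi(R'_{ij})$. We use the tangent lines to $h$ at $0$ and at
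$c'$. Their slopes are $\sigma$ and $\sigma\omega$, where $\omega\asymp1$.
At the pairs we use $h(t)\ge h(-1)$. By \eqref{BPhi},
\begin{align}
E-E(\BP)&\ge\sigma\Bigl(|z|^2-\sum|v_p|^2+2z\cdot z'+\omega|z'|^2\Bigr)
+c_0\sigma\Sigma\notag\\
&\ge\sigma\Bigl(c_0\Sigma-C|z|^2-\sum|v_p|^2\Bigr).
\label{A}
\end{align}

The space $\U_2$ has dimension $(k-1)+(M+1)=d$. By \eqref{form},
$\|R\|=o(1)$, and Lemma \ref{frame}, we have
$|x|^2\lesssim\sum_j(x\cdot x_j)^2$ for all $x\in\R^d$. For $x=v_p$,
$p=\{i,l\}$, this gives
\[
|v_p|^2\lesssim\sum_{j\notin p}(R'_{ij}+R'_{lj})^2+|v_p|^4.
\]
Since $\max|v_p|$ and $\max|R'_{ij}|$ are $o(1)$, we get
$\sum|v_p|^2\lesssim\sum^*(R'_{ij})^2=o(1)\Sigma$.

Now take $x=z$ and put $\rho_j=\sum^*_{i\in T}R'_{ij}$. Then
$z\cdot x_j=\rho_j$ for $j\in S$, and $z\cdot x_j=\rho_j+|v_p|^2/2$ for
$j\in p$. Since $z=o(1)$, we have $\max|\rho_j|=o(1)$. Since also
$m/\sigma=o(1)$, inequality \eqref{Jensen} gives
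\[
|z|^2\lesssim\sum\rho_j^2+\sum|v_p|^4=o(1)\Sigma.
\]
By \eqref{A}, $0\ge E-E(\BP)\gtrsim\sigma\Sigma$. Hence $\Sigma=0$ and all
$v_p=0$. That is, $X$ has the Gram matrix of $\BP$.
$\square$
\medskip

{\bf Case (B).}
We first estimate $z$ in Case 2. By \eqref{z} and \eqref{Jensen},
\[
|z|^2=m^2a+O(m/d)+o(1+m^2/d),\qquad a\asymp1/d.
\]
Since $|z|\gtrsim1$, it follows that
\begin{equation}
\label{zB}
m^2\gtrsim d,\qquad |z|^2\asymp m^2/d\qquad\text{in Case 2}.
\end{equation}
Thus in both Cases 1 and 2 we have $m^2\gtrsim d$ and $mM\gtrsim d$.

Let $\bar a$, $\bar b$, $\bar c$ be the means of the ordinary entries of
$G$ in $T\times T$, $T\times S$, $S\times S$, respectively. Let $\bar t$ be
the mean of the entries at the pairs. Let $\bar G$ be obtained from $G$ by
replacing each off-diagonal entry by the corresponding mean. Let $R'$ agree
with $G-\bar G$ at the ordinary entries outside $S\times S$, and be zero
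elsewhere. Let $R''$ agree with $G-\bar G$ at the pairs, and be zero
elsewhere. Put $\Sigma=\sum\Phi(R'_{ij})$.

By Jensen's inequality and (B),
$m(m-2)\Phi(\bar a-a)+mM\Phi(\bar b-b)=o(1)$. Hence
$\bar a,\bar b=O(1/d)$ and $\Sigma=o(1)$. By convexity of $h$ and
\eqref{BPhi},
\begin{equation}
\label{B1}
E\ge m(m-2)h(\bar a)+mh(\bar t)+2mMh(\bar b)+M(M-1)h(\bar c)
+c_0\sigma\Sigma.
\end{equation}

Define $\Pi$ as in Section 5, and put
\[
\alpha=|z|/m,\qquad \beta=|z'|/M,\qquad \bar v=z/k,\qquad
V=\tr(G\Pi)=\frac12\sum|v_p-\bar v|^2.
\]
Since $\|R\|=o(1)$, formula \eqref{V} holds, and (B) gives $V=o(1)$.
We have $m(1+\bar t)=\sum|v_p|^2=2V+2m\alpha^2$. Expanding $|z|^2$,
$z\cdot z'$, and $|z'|^2$, we find
\begin{gather*}
\bar t=2\alpha^2-1+\frac{2V}m,\qquad
\bar a=\alpha^2-\frac{2V}{m(m-2)},\\
\bar b\ge-\alpha\beta,\qquad 1+(M-1)\bar c=M\beta^2.
\end{gather*}
In particular, $\alpha^2=O(1/d)$, so $h'(\alpha^2)\lesssim\sigma$.
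Comparing \eqref{B1} with \eqref{EPY}, we obtain
\begin{equation}
\label{B2}
E\ge E(\PY(\alpha,\beta))+\sigma(c_0\Sigma-CV).
\end{equation}

We claim that $V=o(1)\Sigma$. Put $\rho=R'\one_T$. By \eqref{Jensen} and
$\Sigma=o(1)$, we have $\max|\rho_j|=o(1)$, and then
$|\rho|^2\le(o(1)+m/\sigma)\Sigma$. So in Case 2, by \eqref{zB},
\begin{equation}
\label{rho}
|\rho|^2=o(1)|z|^2\Sigma.
\end{equation}
For all $x\in\R^d$ we have
\begin{equation}
\label{B3}
|x|^2\lesssim\sum_j(x\cdot x_j)^2+(x\cdot z)^2/|z|^2,
\end{equation}
where the last term is omitted in Case 1. Indeed, in Case 1, Lemma
\ref{frame} applies to $\U_1$ by \eqref{form} and \eqref{size2}, and
$\dim\U_1=d$. In Case 2 it applies to $\U_2$, and $U$ is a hyperplane. The
vector $(z\cdot x_j)_j-\rho$ is constant on $S$ and on each pair, hence
orthogonal to $\U_2$. By \eqref{rho}, the projection of $z/|z|$ to $U$ is
$o(1)$. So $z/|z|$ is close to a unit normal of $U$, which gives
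\eqref{B3}.

Apply \eqref{B3} to $x=v_p-\bar v$ and sum over $p$. We get
\begin{equation}
\label{B4}
V\lesssim\|G\Pi\|^2+|\Pi G\one_T|^2/|z|^2,
\end{equation}
again without the last term in Case 1. Here
\[
G\Pi=(\bar G+R'+R'')\Pi,\qquad \Pi G\one_T=\Pi(\rho+R''\one_T).
\]
We have $\bar G\Pi=(1+\bar t-2\bar a)\Pi=\frac V{k-1}\Pi$, so
$\|\bar G\Pi\|^2=o(1)V$. Next, $\|R'\|^2=o(1)\Sigma$, because
$\max|R'_{ij}|=o(1)$. Finally, the entry of $G$ at a pair $p$ is
$|v_p|^2/2-1$, and $\max|v_p|=o(1)$. Hence
\[
|R''\one_T|^2=\|R''\|^2\le\sum\bigl(|v_p|^2-|\bar v|^2\bigr)^2
\le\sum|v_p+\bar v|^2|v_p-\bar v|^2=o(1)V.
\]
With \eqref{rho} and \eqref{zB}, inequality \eqref{B4} becomes
$V\le o(1)\Sigma+o(1)V$. This proves the claim.

Since $X$ is a minimizer, \eqref{B2} now gives $\Sigma=V=0$, and equality
holds in \eqref{B1} and \eqref{B2}. The function $h$ is strictly convex and
strictly increasing. So all the off-diagonal entries in $S\times S$ equal
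$\bar c$, and $\bar b=-\alpha\beta$. Thus $X$ has the Gram matrix of
$\PY(\alpha,\beta)$. By minimality, this pyramid is $\PY$.
$\square$
\medskip

We have shown that $X$ is congruent to $\BP$ in Case (A) and to $\PY$ in
Case (B). If $k\le(\gamma(\kappa)-\varepsilon)\sqrt d$, then
$E\le E(\BP)\le E^*-c_0d$ by Lemma \ref{EBP}, which excludes (B). If
$k\ge(\gamma(\kappa)+\varepsilon)\sqrt d$, then either $k>d^{3/5}$, or
$E(\BP)>E^*$ by the same lemma. Each of these excludes (A). This proves
Theorem \ref{MainThm}.

{\footnotesize

\begin{thebibliography}{99}

\bibitem{Bal}
I. Balla, {\it Small codes}, arXiv: 2305.19047.

\bibitem{BBC}
B. Ballinger, G. Blekherman, H. Cohn, N. Giansiracusa, E. Kelly, and
A. Sch\"urmann,
{\it Experimental study of energy-minimizing point configurations on
spheres}, Experiment. Math. 18 (2009), 257--283.

\bibitem{BC}
B. Bukh and C. Cox,
{\it Nearly orthogonal vectors and small antipodal spherical codes},
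Israel J. Math. 238 (2020), 359--388.

\bibitem{CK}
H. Cohn and A. Kumar,
{\it Universally optimal distribution of points on spheres},
J. Amer. Math. Soc. 20 (2007), 99--148.

\bibitem{DLT}
P. D. Dragnev, D. A. Legg, and D. W. Townsend,
{\it Discrete logarithmic energy on the sphere},
Pacific J. Math. 207 (2002), 345--357.

\bibitem{DM}
P. D. Dragnev and O. R. Musin,
{\it Log-optimal $(d+2)$-configurations in $d$-dimensions},
arXiv: 1909.09909.

\bibitem{KLT}
L. Kryvonos, L. Liehr, and M. A. Taylor,
{\it Energy minimization for eight points on the sphere},
arXiv: 2609.22077.

\bibitem{Kup}
W. Kuperberg,
{\it Optimal arrangements in packing congruent balls in a spherical
container}, Discrete Comput. Geom. 37 (2007), 205--212.

\bibitem{Ran}
R. A. Rankin,
{\it The closest packing of spherical caps in $n$ dimensions},
Proc. Glasgow Math. Assoc. 2 (1955), 139--144.

\bibitem{Sch1}
R. E. Schwartz,
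{\it The 5 electron case of Thomson's problem}, arXiv: 1001.3702.

\bibitem{Sch2}
R. E. Schwartz,
{\it Divide and conquer: a distributed approach to five point energy
minimization}, arXiv: 2301.05090.

\bibitem{Tum}
A. Tumanov,
{\it Minimal biquadratic energy of 5 particles on 2-sphere},
Indiana Univ. Math. J. 62 (2013), 1717--1731.

\end{thebibliography}
}
\end{document}
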